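\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\pair}[1]{[\![#1]\!]}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\ff}{\mathbf f}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\te}{\tilde e}

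\begin{document}

\title{Stable solitary waves\\ in constant vorticity flows of infinite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider pure gravity waves on infinitely deep water with constant vorticity. Small periodic waves on such a flow are known to be unstable for every value of the vorticity. We prove that the small solitary waves are spectrally stable, and that they are nonlinearly orbitally and asymptotically stable as long as the solution obeys a Sobolev bound. That bound may be as large as a negative power of the size of the perturbation, and no spatial localization of the perturbation is assumed. The waves decay algebraically, and they are saddle points of the energy at fixed momentum with infinitely many directions of each sign. Neither exponential weights nor the usual energy method therefore applies. The proof combines a nonlinear weighted energy inequality with explicit solutions of the adjoint linearized Benjamin--Ono equation.
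\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about two-dimensional waves of permanent form on deep water with constant vorticity, under gravity and without surface tension. The perturbations are two dimensional and leave the vorticity unchanged. The question is whether a shear current can support a wave that is stable. We show that it can.

For periodic waves the known results point the other way. The Benjamin--Feir instability of small irrotational Stokes waves was proved by Bridges and Mielke \cite{BM} in finite depth and by Nguyen and Strauss \cite{NS} in infinite depth; see also \cite{BMV}. In finite depth, Rodrigues, Sun and Yang \cite{RSY} proved generic spectral instability at arbitrary amplitude, and Rodrigues and Sun \cite{RS} deduced nonlinear instability. Chen and Nguyen \cite{CN} showed that a strong enough shear removes the Benjamin--Feir instability in deep water. However, Hsiao, Hur and Yang found high-frequency instabilities which survive the shear. In finite depth these occur whenever an explicit coupling coefficient is nonzero \cite{HHY1}. In infinite depth they conclude that small Stokes waves are unstable for every constant vorticity \cite{HHY2}.

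Without vorticity there are no solitary gravity waves on deep water \cite{Hur,IT20}. With vorticity $\omega\ne0$, long waves on one branch of the dispersion relation obey the Benjamin--Ono equation, as derived by Shrira \cite{Shr} and justified by Ifrim, Rowan, Tataru and Wan \cite{IRTW}. Rowan and Wan \cite{RW} constructed exact solitary waves near the Benjamin--Ono soliton, with speed slightly above $g/|\omega|$. The soliton is orbitally and asymptotically stable for the model equation \cite{Ben,KM}, but the approximation covers only a finite time and one branch.

For the Euler equations, nonlinear stability of solitary waves is known with surface tension, conditionally on an a priori bound, by the work of Mielke \cite{Mie} and Buffoni \cite{Buf}. It rests on the wave being a minimizer of the energy at fixed momentum. For pure gravity waves the second variation has infinitely many positive and negative directions, and the interaction of the two signs is what produces the instabilities in \cite{HHY1,HHY2}. The closest earlier result is that of Pego and Sun \cite{PS}, who proved \emph{linear} stability of small irrotational solitary waves in finite depth, in exponentially weighted spaces. Such weights are not available in deep water, where the waves decay like $x^{-2}$ and the dispersion relation is not analytic. We know of no published nonlinear stability theorem, conditional or not, for a solitary pure gravity wave, and of no earlier example of a spectrally stable nontrivial gravity wave on deep water.

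By reflection we may take $\omega>0$. Let $u=(\eta,\psi)$ consist of the surface elevation and the surface potential. Let $u_c(x+ct)$ be the solitary waves of Proposition~\ref{prop:wave}, and put
\[
 c_*=\frac g\omega(1+\e),\qquad u_*=u_{c_*},\qquad
 \|(\eta,\psi)\|_*^2=\|\eta\|_{L^2}^2+\big\||D|^{1/2}(\psi-B_*\eta)\big\|_{L^2}^2 .
\]
Here $B_*$ is the vertical velocity on the surface of $u_*$, so that $\|\cdot\|_*$ is the energy norm of Alinhac's good unknown. We write $\jb x=(1+x^2)^{1/2}$.

\begin{theorem}[Stability of solitary waves]\label{thm:main}
There are absolute constants $s,M,\e_0>0$ with the following property. For $g,\omega>0$ and $0<\e<\e_0$ there are $C,\delta_0>0$ such that these statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The equations linearized at $u_*$, in the moving frame, generate a group for the norm $\|\cdot\|_*$. The spectrum of the generator lies on the imaginary axis. Every solution $v(t)$ is the sum of a linear combination of $\partial_xu_*$ and $\partial_cu_c|_{c=c_*}$ and a remainder of norm at most $C\|v(0)\|_*$, for all $t\ge0$.
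\item Let $K\ge1$, and let $u\in C([0,T);H^s\times H^s)$, $T\le\infty$, solve the water wave equations with
\begin{equation}\label{eq:hyp}
 \sup_{0\le t<T}\|u(t)\|_{H^s\times H^s}\le K,\qquad \delta:=\|u(0)-u_*\|_*\le\delta_0K^{-M}.
\end{equation}
Then there are $C^1$ functions $\xi(t)$ and $c(t)$ such that, for $0\le t<T$,
\[
 \|u(t,\cdot-\xi(t))-u_*\|_*+|c(t)-c_*|+|\dot\xi(t)-c_*|\le C\delta,
\]
and
\[
 \int_0^T\!\!\int_\R\jb x^{-11/10}\big|\eta(t,x-\xi(t))-\eta_{c(t)}(x)\big|^2\,dx\,dt\le C\delta^2 .
\]
\item If $T=\infty$ in \textup{(ii)}, then $c(t)$ and $\dot\xi(t)$ converge to a common limit $c_+$. Moreover, $(\eta,\psi_x,|D|\psi)(t,\cdot-\xi(t))$ converges, uniformly on compact sets, to the corresponding quantities for $u_{c_+}$.
\end{enumerate}
\end{theorem}

Part (i) is unconditional. Parts (ii) and (iii) are conditional in the sense of \cite{Mie}: we do not prove that solutions stay smooth for all time. They say that a perturbation of size $\delta$ can destroy the wave only if the $H^s$ norm first grows to order $\delta^{-1/M}$. We do not optimize $s$ or $M$, and we do not treat large waves or finite depth. For solutions that are periodic in time up to translation, the bound holds automatically. Hence (iii) shows that every such solution with $\delta\le\delta_0K^{-M}$ is a solitary wave.

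The proof uses the fact that the solitary wave outruns every linear wave. A disturbance therefore meets it only once, and the repeated amplification suffered along a periodic wave does not occur. We express this by an energy inequality with a decreasing weight. Far from the wave the nonlinear terms are controlled by the exact conservation of energy. Near the wave the inequality leaves one error term, which involves only long waves on the Benjamin--Ono branch. We bound it by testing against explicit adjoint solutions, which move upstream as time runs backward. There the weight gives more dissipation, and the estimate closes.

Several ingredients come from earlier work. Monotone weighted quantities were used for solitons by Martel and Merle \cite{MM}, and with algebraic weights by Kenig and Martel \cite{KM}; Lemma~\ref{lem:flat} is a variant of their commutator estimate. Passing to an integrable long-wave limit goes back to \cite{FP,PS}. Stability with an indefinite energy was obtained for lattices by Mizumachi \cite{Miz} and, conditionally, for the Euler--Poisson system by Bae, Cuccagna and Maeda \cite{BCM}. Alazard, Ifrim and Tataru \cite{AIT} proved a Morawetz inequality for water waves near rest under an a priori bound. Our adjoint solutions are a form of the squared eigenfunctions used by Matsuno and Kaup \cite{MK}; we verify directly the properties that we need.

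Section~\ref{sec:ww} sets up the equations, and Section~\ref{sec:wave} constructs the waves. Section~\ref{sec:lin} derives the weighted inequality for the linearized problem. Section~\ref{sec:BO} closes it and proves part (i). Section~\ref{sec:nl} proves parts (ii) and (iii). Four auxiliary estimates are proved in the appendix.

\section{The water wave problem}\label{sec:ww}

The fluid occupies $y<\eta(t,x)$ and has velocity $(\Phi_x-\omega y,\Phi_y)$, where $\Phi$ is harmonic and decays at infinity. Let $\psi$ be the trace of $\Phi$, and let $\Psi$ be the decaying harmonic conjugate, with $\Psi_y=\Phi_x$. Define
\[
 \Lambda(\eta)\psi=-\Psi|_{y=\eta},\qquad G(\eta)=\partial_x\Lambda(\eta).
\]
Then $G$ is the Dirichlet--Neumann operator and $\Lambda^2=-I$. Also $\Lambda(0)=H$ is the Hilbert transform, with symbol $-i\operatorname{sgn}k$. The surface values of $\Phi_y$ and $\Phi_x$ are
\[
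 B=\frac{G\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad U=\psi_x-B\eta_x .
\]

Take $1/\omega$ as the unit of time and $g/(\e\omega^2)$ as the unit of length. From now on $\omega=1$ and $g=\e$. The equations of motion \cite{Wah} are $u_t=F(u)$, where
\begin{equation}\label{eq:ww}
 F(u)=\big(G\psi+\eta\eta_x,\ -\e\eta-N+\eta\psi_x+\Lambda\psi\big),\qquad
 N=\tfrac12\psi_x^2-\tfrac12(1+\eta_x^2)B^2 .
\end{equation}
See \cite{IT19} for the local Cauchy theory. These operators depend smoothly on $\eta$. For $f=(f_1,f_2)$ and $\varphi=f_2-Bf_1$, the shape derivative formula \cite[Chapter 3]{Lan} gives
\begin{equation}\label{eq:shape}
 d(\Lambda\psi)[f]=\Lambda\varphi-Uf_1,\qquad
 d(G\psi)[f]=G\varphi-(Uf_1)_x,\qquad
 dN[f]=Uf_{2,x}-BG\varphi+BU_xf_1 .
\end{equation}

The energy and its quadratic part are
\[
 E(u)=\frac12\int\big(\psi G\psi+\e\eta^2-\eta^2\psi_x+\tfrac13\eta^3\big)dx,\qquad
 \tfrac12\jb{u,u}_E=\frac12\int(\e\eta^2+\psi|D|\psi)\,dx .
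\]
Put $E_3(u)=E(u)-\frac12\jb{u,u}_E$. Then $dE(u)[f]=\jb{Z(u),f}_E$, where
\[
 Z(u)=\Big(\eta+\e^{-1}\big(N-\eta\psi_x+\tfrac12\eta^2\big),\ -H\big(\Lambda\psi+\tfrac12\eta^2\big)\Big),\qquad dZ(0)=I .
\]
With $F_1(\eta,\psi)=(|D|\psi,-\e\eta+H\psi)$ and $F_2(u)=F(u)-F_1u$, we have
\begin{equation}\label{eq:ham}
 F(u)=F_1Z(u).
\end{equation}
Since $F_1$ is skew-symmetric for $\jb{\cdot,\cdot}_E$, the energy is conserved.

We write $\|\cdot\|$ for the $L^2$ norm and $\jb{\cdot,\cdot}$ for the real part of the $L^2$ inner product. Let $H^{m,l}=\jb x^{-l}H^m$, and set
\[
 \bd\psi=(\psi_x,|D|\psi),\qquad \ff(u)=(\eta,\bd\psi),\qquad \pair Y=(Y_0,\,Y_1+HY_2).
\]
We call $\ff(u)$ the \emph{fields} of $u$. Convolution with $\jb x^{-\alpha}$, $\alpha>1$, is bounded on $H^{0,l}$ for $|l|<\alpha-\frac12$. Also $|D|=\kappa*(1-\partial_x^2)^2$ with $|\kappa|\lesssim\jb x^{-2}$.

Each estimate in the paper uses a finite number of derivatives, which does not depend on any parameter. We denote this number by $n$ and let it increase from line to line. The index $s$ is then chosen large in terms of its final value.

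The following lemma, proved in Appendix~\ref{A:DN}, says that the nonlinear part of $\Lambda$ is almost local in the fields.

\begin{lemma}\label{lem:DN}
For every $n$ there is $n'$ such that, if $\eta\in H^{n'+1}$ is small in $C^{n'}$, then
\[
 \Lambda(\eta)\varphi=H\varphi+Y_1+HY_2,\qquad G(\eta)\varphi=|D|\varphi+\partial_xY_1+|D|Y_2,\qquad (Y_1,Y_2)=\cK\,\bd\varphi .
\]
Here $\cK$ is a matrix of integral operators whose kernel satisfies, for $i,j\le n$,
\begin{equation}\label{eq:kernel}
 |\partial_x^i\partial_y^j\cK(x,y)|\lesssim\jb{x-y}^{-2}\big(\eta^*(x)+\eta^*(y)\big),\qquad
 \eta^*=\jb\cdot^{-2}*\sum_{j\le n'}|\partial^j\eta| .
\end{equation}
\end{lemma}

\section{Solitary waves of sufficiently small amplitude}\label{sec:wave}

Let
\[
 Q(x)=\frac2{1+x^2},\qquad Q_\nu(x)=\nu Q(\nu x),\qquad L=|D|+1-2Q .
\]
Then $(|D|+\nu)Q_\nu=Q_\nu^2$, and the kernel of $L$ in $L^2$ is spanned by $Q'$ \cite{Ben}. The waves below are those of \cite{RW}. We give a short construction because we need bounds uniform in $\e$. From here on we label them by $\nu$, so that $u_*=u_1$.

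\begin{proposition}[The solitary waves]\label{prop:wave}
Fix $n$. For small $\e>0$ and $\nu\in[\frac12,2]$, equation \eqref{eq:ww} has a solution $u_\nu(x+c_\nu t)$ with $c_\nu=\e(1+\e\nu)$, $\eta_\nu$ even and $\psi_\nu$ odd. It is $C^1$ in $\nu$. For $j=0,1$,
\begin{equation}\label{eq:profile}
 \partial_\nu^ju_\nu=(2\e^2\partial_\nu^jQ_\nu,0)+\pair{Y},\qquad \|Y\|_{H^{n,7/5}}\lesssim\e^3 .
\end{equation}
Moreover, $\frac d{d\nu}E(u_\nu)>0$.
\end{proposition}

\begin{proof}
Parametrize the surface conformally by $\alpha\mapsto\alpha+Hy+iy$. The kinematic condition says that $\Psi=\frac12y^2-cy$ there, and the potential is $H$ of this function. The relative tangential velocity, multiplied by the length element, is therefore $c-y+\frac12|D|(y^2)-y|D|y$. Bernoulli's condition becomes
\[
 c-y+\tfrac12|D|(y^2)-y|D|y=\sqrt{c^2-2\e y}\,\sqrt{(1+|D|y)^2+y_\alpha^2}.
\]
Put $c=c_\nu$ and $y=2\e^2q$, and divide by $2\e^3$. The result is
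\[
 (|D|+\nu)q-q^2+\e\,\mathcal R(\e,\nu,q)=0,
\]
where $\mathcal R$ is smooth near $\e=0$, as a map from $H^{m,7/5}$ to $H^{m-1,7/5}$ with $m$ large. The operator $|D|+\nu$ is an isomorphism between these spaces, and multiplication by $Q_\nu$ is compact. Hence the linearization at $q=Q_\nu$ is invertible on even functions. The implicit function theorem gives $q=Q_\nu+O(\e)$, smoothly in $\nu$.

Define $\eta_\nu(\alpha+Hy(\alpha))=y(\alpha)$. Since $Hy=O(\e^2)$ in $H^m$, the first component of \eqref{eq:profile} follows. Next,
\[
 \psi_\nu=-\Lambda(\eta_\nu)\big(c_\nu\eta_\nu-\tfrac12\eta_\nu^2\big),
\]
so the second component follows from Lemma~\ref{lem:DN} and \eqref{eq:shape}. Finally,
\[
 dE(u_\nu)[\partial_\nu u_\nu]=\e\int\eta_\nu\partial_\nu\eta_\nu\,dx+O(\e^6)=2\e^5\|Q\|^2+O(\e^6).\qedhere
\]
\end{proof}

Let $U$ and $B$ now refer to $u_\nu$, and write $c=c_\nu$. The relative horizontal velocity and the Taylor coefficient are $V=c+U-\eta_\nu$ and $A=\e+VB_x$. In $H^{n,7/5}$,
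\begin{equation}\label{eq:coef}
 V-c=-2\e^2Q_\nu+O(\e^3),\qquad B=O(\e^3),\qquad A-\e=O(\e^4).
\end{equation}

\section{The linearized problem}\label{sec:lin}

In this section all implicit constants are independent of $\e$, of $\nu$, and of the parameter $R$ introduced below.

\subsection{The good unknown}

For a perturbation $v=(v_1,v_2)$ put
\[
 T_\nu v=\big(\sqrt A\,v_1,\ v_2-Bv_1\big),\qquad T_0v=(\sqrt\e\,v_1,\ v_2).
\]
We regard $w=(r,\varphi)=T_\nu v$ as an element of $\cX=L^2\times\dot H^{1/2}$, with $\|w\|_\cX^2=\|r\|^2+\||D|^{1/2}\varphi\|^2$. By \eqref{eq:shape}, the operator $T_\nu$ conjugates $dF(u_\nu)-c\partial_x$ to
\[
 \cL_\nu w=\Big(-(Vr)_x+\frac{VA_x}{2A}r+\sqrt A\,G\varphi,\ \ -V\varphi_x-\sqrt A\,r+\Lambda\varphi\Big).
\]
Write $\cL_\nu=\cL^0+\cP$, where
\[
 \cL^0w=\big(-cr_x+\sqrt\e|D|\varphi,\ -c\varphi_x-\sqrt\e\,r+H\varphi\big).
\]

\subsection{The problem at zero amplitude}

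Let $\mu=\sqrt{\frac14+\e|k|}-\frac12$ and $m(k)=\mu\operatorname{sgn}k$. Let $\sC$ and $\sS$ be the multipliers with symbols $\sqrt{(1+\mu)/(1+2\mu)}$ and $\sqrt{\mu/(1+2\mu)}$. Let $\Pi_\pm$ be the projections on $\pm k>0$. Define $\cU w=\ba=(a_0,a_+,a_-)$ by
\[
 a_0=\sC r+\sS H|D|^{1/2}\varphi,\qquad a_\pm=\Pi_\pm\big(\sS Hr+\sC|D|^{1/2}\varphi\big).
\]
Since $\sC^2+\sS^2=1$, this is an isometry from $\cX$ into $L^2(\R;\mathbb C^3)$. Its adjoint $\cU^*\bb=(r,\varphi)$ is given by
\[
 r=\sC b_0-\sS H\tilde b,\qquad |D|^{1/2}\varphi=-\sS Hb_0+\sC\tilde b,\qquad \tilde b=\Pi_+b_++\Pi_-b_- .
\]
Using $\mu(1+\mu)=\e|k|$, one checks that $\cU\cL^0=-ih(D)\cU$, where $h=\operatorname{diag}(h_0,h_+,h_-)$ and
\[
 h_0=ck-m(k),\qquad h_\pm=ck+m(k)\pm1 .
\]
We use these formulas for all $k\in\R$. Since $m'=\e(1+4\e|k|)^{-1/2}$,
\begin{equation}\label{eq:group}
 h_0'\gtrsim\e^2\big(1+\min(|k|,\e^{-1})\big),\qquad h_\pm'\ge\e .
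\end{equation}
Thus all linear waves move to the right in the frame of the solitary wave. The component $a_0$ is real and is the Benjamin--Ono branch.

Let $\cM^p$ be the class of symbols $q$ with
\[
 |\partial^j(q(k)-q(0))|\le C_j|k|^{1/2-j}\quad(0<|k|\le1),\qquad |\partial^jq(k)|\le C_j|k|^{p-j}\quad(|k|\ge1).
\]
Such a symbol is a classical symbol plus a compactly supported one whose kernel is $O(\jb x^{-3/2})$. Hence $q(D)$ maps $H^{j,l}$ to $H^{j-p,l}$ for $|l|<1$. Also, for large $J$,
\begin{equation}\label{eq:conv}
 q(D)=\kappa_q*(1-\partial_x^2)^J,\qquad |\kappa_q|\lesssim\jb x^{-3/2},\qquad|\kappa_q'|\lesssim\jb x^{-5/2}.
\end{equation}
If $q$ is smooth up to $k=0$ from each side, then $|\kappa_q|\lesssim\jb x^{-2}$.

The following facts are read off from the formulas, with bounds uniform in $\e$.
\begin{enumerate}[label=(M\arabic*)]
\item The maps $\bb\mapsto\ff(\cU^*\bb)$ and $Y\mapsto\cU\pair Y$ are multipliers in $\cM^{1/2}$. The entries giving $r$ lie in $\cM^0$. The entries acting on $b_0$ are smooth up to $k=0$ from each side.
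\item The multipliers $\e^{-1/2}\sS\Pi_\pm$ lie in $\cM^{1/2}$, and $\e^{-1}(\sC-1)$ lies in $\cM^1$.
\item $h_0=\e^2k(\nu+|k|)+\e^3q$ with $q\in\cM^3$.
\end{enumerate}
The point of (M1) is that $H$ and $\Pi_\pm$ always appear together with a factor that vanishes at $k=0$.

\subsection{The weights}

Put
\[
 \varpi=\jb x^{-11/10},\qquad \|f\|_\varpi=\|\varpi^{1/2}f\|,\qquad \|f\|_\loc=\|\jb x^{-3/5}f\|\le\|f\|_\varpi .
\]
Fix a smooth $\theta$ with values in $[0,1]$, equal to $1$ for $x\le-1$ and to $0$ for $x\ge1$. For $R\ge1$ define $\rho=\rho_R>0$ and $\chi=\chi_R$ by
\[
 \rho_R^2=\varpi\,\big(1+\theta(x)\jb x^{1/5}\jb{x/R}^{-1/5}\big),\qquad \chi_R(x)=1+\int_x^\infty\rho_R^2\,dy .
\]
Uniformly in $R$, we have $|\partial^j\rho|\lesssim\jb x^{-9/20-j}$ and $|\partial^j\chi|\lesssim\jb x^{1/10-j}$. For fixed $R$, the function $\chi$ is bounded and $\rho^2$ is comparable to $\varpi$. The limit $\rho_\infty^2$ is of size $|x|^{-9/10}$ upstream, so it is not integrable.

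The next two lemmas are proved in Appendices~\ref{A:flat} and \ref{A:pot}.

\begin{lemma}\label{lem:flat}
For $\ba\in H^1$, we have $\jb{i[h(D),\chi]\ba,\ba}=-\jb{h'(D)\rho\ba,\rho\ba}+O(\e^2\|\ba\|_\loc^2)$.
\end{lemma}

\begin{lemma}\label{lem:pot}
Let $\ba=\cU w\in H^2$ and $|\nu-1|\le\e^{1/2}$. Then, for $\chi=\chi_R$ or $\chi=1$,
\begin{equation}\label{eq:pot1}
 |\jb{\chi\ba,\cU\cP w}|\lesssim\e^2\|\ba\|_\loc^2 .
\end{equation}
For $\zeta\in H^{4,7/10}$,
\begin{equation}\label{eq:pot2}
 \Big|\int(\cU\cL_\nu w)_0\,\zeta\,dx-\e^2\int a_0\,L\zeta_x\,dx\Big|\lesssim\e^{5/2}\|\ba\|_\loc\|\zeta\|_{H^{4,7/10}} .
\end{equation}
\end{lemma}

\subsection{The weighted energy inequality}

Put $w_1=(2\e^{5/2})^{-1}T_\nu\partial_xu_\nu$ and $w_2=(2\e^{5/2})^{-1}T_\nu\partial_\nu u_\nu$. If $|\nu-1|\le\e^{1/2}$, then \eqref{eq:profile}, (M1) and (M2) give
\begin{equation}\label{eq:modes}
 \cU w_1=(Q',0,0)+O(\e^{1/2}),\qquad \cU w_2=((xQ)',0,0)+O(\e^{1/2})\qquad\text{in }H^{0,7/10}.
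\end{equation}
Consider a real solution on $[0,T]$ of
\begin{equation}\label{eq:forced}
 w_t=\cL_\nu w-\beta_1w_1-\beta_2w_2+\cN,\qquad \jb{a_0,Q}=\jb{a_0,Q'}=0,\qquad|\nu-1|\le\e^{1/2}.
\end{equation}
Here $\nu$, $\beta_1$ and $\beta_2$ may depend on $t$, and $\ba=\cU w\in C([0,T];H^2)\cap C^1([0,T];L^2)$. Define the dissipation
\[
 \mathcal D=\big\|\big(1+\min(|D|,\e^{-1})\big)^{1/2}\rho a_0\big\|^2+\e^{-1}\big(\|\rho a_+\|^2+\|\rho a_-\|^2\big)\ge\|\rho\ba\|^2\ge\|\ba\|_\varpi^2 .
\]

\begin{proposition}\label{prop:mor}
For small $\e$, solutions of \eqref{eq:forced} satisfy
\begin{equation}\label{eq:beta}
 |\beta_1|+|\beta_2|\lesssim\e^2\|\ba\|_\loc+\|\cU\cN\|_\varpi .
\end{equation}
With $j(t)=\e^{1/2}\|\ba\|_\loc+\e^{-2}\|\cU\cN\|_\varpi$,
\begin{equation}\label{eq:weak}
 \Big|\frac d{dt}\int a_0\zeta-\e^2\int a_0L\zeta_x+\int\big(\beta_1Q'+\beta_2(xQ)'\big)\zeta\Big|\lesssim\e^2j(t)\|\zeta\|_{H^{4,7/10}} .
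\end{equation}
There are $c_0,C_0>0$, independent of $\e$ and $R$, such that
\begin{equation}\label{eq:mor}
 \frac12\frac d{dt}\jb{\chi\ba,\ba}+c_0\e^2\mathcal D\le C_0\e^2\|\ba\|_\loc^2+C_0\e^{-2}\|\cU\cN\|_\varpi^2+\jb{\chi\ba,\cU\cN}.
\end{equation}
\end{proposition}

\begin{proof}
Pair the equation for $a_0$ with $Q'$ and $Q$. By \eqref{eq:modes}, the matrix multiplying $(\beta_1,\beta_2)$ is
\[
 \operatorname{diag}\big(\|Q'\|^2,\tfrac12\|Q\|^2\big)+O(\e^{1/2}).
\]
Thus \eqref{eq:pot2} gives \eqref{eq:beta}, and then \eqref{eq:weak}. Next,
\[
 \frac12\frac d{dt}\jb{\chi\ba,\ba}=\frac12\jb{i[h(D),\chi]\ba,\ba}+\jb{\chi\ba,\cU\cP w}-\sum_i\beta_i\jb{\chi\ba,\cU w_i}+\jb{\chi\ba,\cU\cN}.
\]
By \eqref{eq:modes}, $|\jb{\chi\ba,\cU w_i}|\lesssim\|\ba\|_\loc$. Now apply Lemma~\ref{lem:flat}, \eqref{eq:group}, \eqref{eq:pot1} and \eqref{eq:beta}.
\end{proof}

\section{The Benjamin--Ono limit}\label{sec:BO}

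The first term on the right of \eqref{eq:mor} has the same size as the dissipation. We now show that it can be absorbed after integration in time.

\subsection{Solutions of the adjoint equation}

For $\hat p\in C_c^\infty(0,\infty)$ define
\[
 \zeta[p]=\frac i2\,p+\Theta\,p_x,\qquad \Theta=\frac{x-i}{x+i},
\]
and let $\mathcal G$ be the linear space of these Schwartz functions.

\begin{lemma}\label{lem:adj}
Let $p(\tau)=e^{-i\tau(D+D^2)}p_0$ with $\hat p_0\in C_c^\infty(0,\infty)$. Then $\zeta=\zeta[p(\tau)]$ satisfies
\[
 \zeta_\tau+L\zeta_x=0,\qquad \int Q'\zeta\,dx=\int(xQ)'\zeta\,dx=0 .
\]
\end{lemma}

\begin{proof}
The function $\zeta$ is holomorphic and decaying in the upper half-plane, so $|D|\zeta_x=-i\zeta_{xx}$. Since $\Theta'=iQ\Theta$ and $p_\tau-ip_{xx}+p_x=0$,
\begin{align*}
 \zeta_\tau-i\zeta_{xx}+\zeta_x&=2Q\Theta p_{xx}+(\Theta'-i\Theta'')p_x,\\
 2Q\zeta_x&=2Q\Theta p_{xx}+(iQ+2Q\Theta')p_x .
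\end{align*}
Both coefficients of $p_x$ equal $(2ix-6)/(x+i)^3$. This proves the equation.

The functions $Q'$ and $(xQ)'$ are combinations of $(x\pm i)^{-2}$. Since $\Theta(i)=0$ and $\Theta'(i)=-i/2$, we have $\zeta_x(i)=0$. The integrals therefore vanish by the residue theorem.
\end{proof}

\subsection{Completeness}

\begin{lemma}\label{lem:complete}
For every $\alpha>0$ there are $k_0,R_0\ge1$ and $\zeta_1,\dots,\zeta_J\in\mathcal G$ with the following property. If $R\ge R_0$ and $f\in L^2$ is real and orthogonal to $Q$ and $Q'$, then
\[
 \|f\|_\loc^2\le\alpha\big\|\big(1+\min(|D|,k_0)\big)^{1/2}\rho_Rf\big\|^2+\sum_{j=1}^J\Big|\int f\zeta_j\,dx\Big|^2 .
\]
\end{lemma}

\begin{proof}
Choose a sequence $(g_j)$ dense in $\mathcal G$ for the norm of $H^{0,3/5}$. If the lemma is false, then for each integer $i$ the inequality fails with $k_0=i$, some $R_i\ge i$, the test functions $ig_1,\dots,ig_i$, and some $f_i$ with $\|f_i\|_\loc=1$.

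The functions $\rho_{R_i}f_i$ are bounded in $L^2$. Their parts with $|k|\ge k_1$ have squared norm at most $1/(\alpha\min(k_1,i))$. Hence a subsequence of $f_i$ converges in $L^2$ on compact sets. Since $\rho_R^2\ge\jb x^{1/10}\jb x^{-6/5}$, it also converges for $\|\cdot\|_\loc$. The limit $f$ is real and nonzero, $\rho_\infty f\in L^2$, and $f$ annihilates $Q$, $Q'$ and $\mathcal G$.

The last property says that the Fourier transform of $\frac i2f-(\Theta f)_x$ vanishes for $k<0$. Let $\phi$ be the Fourier transform of $f/(x+i)\in L^2$. Then $\hat f=i(\phi'+\phi)$ and $\widehat{\Theta f}=i(\phi'-\phi)$. Therefore
\[
 (k-\tfrac12)\phi'=(k+\tfrac12)\phi\qquad(k<0).
\]
It follows that $\phi$ is a multiple of $(k-\frac12)e^k$, and $\hat f$ is a multiple of $ke^k$, for $k<0$.

The transforms of $Q'$ and $(xQ)'$ are $2\pi ike^{-|k|}$ and $2\pi|k|e^{-|k|}$. As $f$ is real, it is a real combination of $Q'$ and $(xQ)'$ plus a polynomial. The polynomial vanishes because $\rho_\infty\notin L^2$. Orthogonality to $Q'$ and $Q$ then gives $f=0$, a contradiction.
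\end{proof}

\subsection{Local energy decay}

\begin{lemma}\label{lem:packet}
Let $\zeta_0\in\mathcal G$. Solutions of \eqref{eq:forced} satisfy
\[
 \int_0^T\Big|\int a_0\zeta_0\,dx\Big|^2dt\le\big(C_1R^{-1/10}+C_2\e\big)\int_0^T\|\rho\ba\|^2dt+C_3\Big(\|\ba(0)\|^2+\int_0^T\|\cU\cN\|_\varpi^2dt\Big).
\]
Here $C_1$ depends only on $\zeta_0$, the constant $C_2$ on $(\zeta_0,R)$, and $C_3$ on $(\zeta_0,R,\e)$.
\end{lemma}

\begin{proof}
Use the time variable $\tau=\e^2t$, and extend $a_0$ and $j$ by zero outside the given interval. Let $\zeta_0=\zeta[p_0]$, and let $\zeta(\tau)$ be as in Lemma~\ref{lem:adj}. By that lemma and \eqref{eq:weak}, for $0\le\sigma\le\min(\tau,2R)$,
\[
 \Big|\int a_0(\tau)\zeta_0\,dx-\int a_0(\tau-\sigma)\zeta(-\sigma)\,dx\Big|\le C(\zeta_0,R)\int_0^{2R}j(\tau-\sigma')\,d\sigma' .
\]
By Young's inequality, the right side contributes to the terms with $C_2$ and $C_3$. For $\tau\le2R$ take $\sigma=\tau$; this gives the term $\|\ba(0)\|^2$. For $\tau\ge2R$, average in $\sigma$ against $R^{-1}\vartheta(\sigma/R)$, where $\vartheta\in C_c^\infty(1,2)$ has integral one. It remains to estimate
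\[
 I(\tau)=\iint R^{-1}\vartheta(\sigma/R)\,a_0(\tau-\sigma,x)\,\zeta(-\sigma,x)\,dx\,d\sigma .
\]

By Plancherel's theorem in $\tau$,
\[
 \|I\|_{L^2_\tau}\le\sup_{\lambda\in\R}\|\rho^{-1}\zeta[p_\lambda]\|\,\|\rho a_0\|_{L^2_\tau L^2_x},\qquad
 p_\lambda=\int R^{-1}\vartheta(\sigma/R)e^{-i\lambda\sigma}p(-\sigma)\,d\sigma .
\]
We have $|\zeta[p_\lambda]|\le|p_\lambda|+|\partial_xp_\lambda|$ and $\hat p_\lambda(k)=\hat\vartheta(R(\lambda-k-k^2))\hat p_0(k)$. The derivative of $k+k^2$ is at least one on the support of $\hat p_0$. Hence $\|\jb{x/R}\zeta[p_\lambda]\|^2\lesssim R^{-1}$, uniformly in $\lambda$.

For $x\le0$ we have $\rho^{-2}\lesssim R^{9/10}\jb{x/R}^2$, so this region contributes $O(R^{-1/10})$ to $\|\rho^{-1}\zeta[p_\lambda]\|^2$. For $x\ge0$ and $\sigma\ge R$, the phase $kx+\sigma(k+k^2)$ has derivative at least $x+R$. Integration by parts gives $|\zeta[p_\lambda](x)|\lesssim(x+R)^{-2}$. Since $\rho^{-2}\le\jb x^{11/10}$, this region contributes $O(R^{-1})$.
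\end{proof}

\begin{proposition}\label{prop:decay}
There is $R\ge1$ such that, for all sufficiently small $\e$, solutions of \eqref{eq:forced} satisfy
\[
 \frac12\|\ba(T)\|^2+\frac{c_0\e^2}2\int_0^T\|\ba\|_\varpi^2dt\le C_\e\Big(\|\ba(0)\|^2+\int_0^T\|\cU\cN\|_\varpi^2dt\Big)+\int_0^T\jb{\chi\ba,\cU\cN}\,dt .
\]
The constant $C_\e$ does not depend on $T$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:complete} with $\alpha=c_0/(8C_0)$. For $R\ge R_0$ and $\e\le1/k_0$,
\[
 \|\ba\|_\loc^2\le(\alpha+\e)\mathcal D+\sum_{j=1}^J\Big|\int a_0\zeta_j\,dx\Big|^2 .
\]
Apply Lemma~\ref{lem:packet} to each $\zeta_j$. Choose first $R$ so that $\sum_jC_1R^{-1/10}\le\alpha$. Then choose $\e$ so that $\e+\sum_jC_2\e\le2\alpha$. The time integral of $C_0\e^2\|\ba\|_\loc^2$ is now at most $\frac12c_0\e^2\int\mathcal D\,dt$, plus the terms multiplying $C_\e$. Integrate \eqref{eq:mor} and use $\chi\ge1$.
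\end{proof}

From now on $R$ and $\e$ are fixed, and constants may depend on them.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Take $\nu=1$. By Appendix~\ref{A:pot}, in the variables $(r,|D|^{1/2}\varphi)$ the operator $\cL_1$ is the sum of a skew-adjoint multiplier, a skew-symmetric pseudodifferential system of order one, and an operator bounded on $L^2$ and $H^2$. By the standard theory of symmetric hyperbolic systems it generates a group on $\cX$ that preserves $\cU w\in H^2$. By density, it suffices to consider such solutions.

Differentiating $F(u_\nu)=c_\nu\partial_xu_\nu$ in $x$ and $\nu$ gives $\cL_1w_1=0$ and $\cL_1w_2=\e^2w_1$. By \eqref{eq:modes} we may write $e^{t\cL_1}w^0=\alpha_1w_1+\alpha_2w_2+w$, where $w$ satisfies the two orthogonality conditions. Then $w$ solves \eqref{eq:forced} with
\[
 \cN=0,\qquad\beta_1=\dot\alpha_1-\e^2\alpha_2,\qquad\beta_2=\dot\alpha_2 .
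\]
Proposition~\ref{prop:decay} and \eqref{eq:beta} bound $\sup_{t\ge0}\|w\|_\cX$ and $\|\beta_i\|_{L^2(0,\infty)}$ by $C\|w^0\|_\cX$. Hence $\|e^{t\cL_1}\|\lesssim\jb t^{3/2}$ for $t\ge0$. The symmetry $(t,x,r,\varphi)\mapsto(-t,-x,r,-\varphi)$ gives the same bound for $t\le0$. The spectrum therefore lies on the imaginary axis.
\end{proof}

\section{Nonlinear stability}\label{sec:nl}

Let $u$ satisfy \eqref{eq:hyp}. The symbol $\lesssim_K$ allows a factor $K^{M'}$, where $M'$ is an absolute constant. Put $\delta_1=(\delta_0K^{-M})^{1/2}$. We write $\gamma$ for any quantity with $\gamma\lesssim_K\delta_1^{1/20}$. If $M\ge40M'$, then $\gamma$ is as small as we please for small $\delta_0$, uniformly in $K$.

\subsection{The modulation equations}

Write
\[
 u(t,\cdot-\xi(t))=u_{\nu(t)}+v(t),\qquad w=T_\nu v,\qquad\ba=\cU w,
\]
and impose $\jb{a_0,Q}=\jb{a_0,Q'}=0$. The test functions are smooth. So these two expressions are $C^1$ functions of $(u,\xi,\nu)$, and they remain so when $u$ is measured by $\|\cdot\|_*$. By \eqref{eq:modes}, their Jacobian in $(\xi,\nu)$ is invertible at $(u_*,0,1)$. The implicit function theorem gives $|\xi(0)|+|\nu(0)-1|\lesssim\delta$.

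By interpolation, $\|\eta(0)-\eta_*\|_{H^1}\lesssim1$. A change of order $\delta$ in the coefficient $B$ therefore changes the good unknown by $O(\delta)$, and $\|\ba(0)\|\lesssim\delta$. The functions $\xi$ and $\nu$ continue as $C^1$ functions as long as
\begin{equation}\label{eq:boot}
 \|\ba(t)\|+|\nu(t)-1|\le\delta_1 .
\end{equation}
We work on an interval where \eqref{eq:boot} holds, and we shall improve it.

Let $\lambda=\dot\xi-c_\nu$. Then $w$ solves \eqref{eq:forced} with $(\beta_1,\beta_2)=2\e^{5/2}(\lambda,\dot\nu)$ and
\begin{equation}\label{eq:N}
 \cN=T_\nu\big(F(u_\nu+v)-F(u_\nu)-dF(u_\nu)v\big)-\lambda T_\nu v_x+\dot\nu(\partial_\nu T_\nu)v .
\end{equation}
We also use the equation in a form that compares $v$ with a wave on the flat state:
\begin{equation}\label{eq:flatform}
 v_t=F(v)-\dot\xi v_x+W,\qquad W=F(u_\nu+v)-F(u_\nu)-F(v)-\lambda\partial_xu_\nu-\dot\nu\partial_\nu u_\nu .
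\end{equation}

\subsection{Multilinear estimates}

For a pair $f$ put $f^\flat=\cU T_0f$, so that $\jb{f,g}_E=\jb{f^\flat,g^\flat}$. Define the envelopes
\[
 e=\jb\cdot^{-3/2}*|\ba|,\qquad\te=e^{49/50}.
\]
Then $\sup e\lesssim\|\ba\|\le\delta_1$, $\|e\|\lesssim\|\ba\|$ and $\|e\|_\varpi\lesssim\|\ba\|_\varpi$. Jensen's inequality gives $\jb\cdot^{-3/2}*\te\lesssim\te$.

Since $\|\ba\|_{H^{s-1}}\lesssim K$, interpolation on unit intervals gives $|\partial^j\ba|\lesssim_K\te$ for $j\le n$, provided $s$ is large. By (M1) and \eqref{eq:conv},
\begin{equation}\label{eq:env}
 |\partial^j\ba|+|\partial^jv^\flat|+|\partial^j\ff(v)|\lesssim_K\te\qquad(j\le n).
\end{equation}
Interpolation on $\R$ shows in the same way that $\|v^\flat\|_{H^n}+\|\ff(v)\|_{H^n}\le\gamma$. Since $\frac{21}{10}\cdot\frac{49}{50}>2+\frac1{20}$,
\begin{equation}\label{eq:gain}
 \int\varpi\,\te^{\,p}\,dx\lesssim\delta_1^{1/20}\|\ba\|_\varpi^2\qquad(p\ge\tfrac{21}{10}).
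\end{equation}
This inequality absorbs the loss of derivatives in the nonlinear terms.

For $l\in\{0,1\}$ and $1\le p\le\infty$ put
\[
 \|f\|_{l,p}=\sum_{j\le n}\|\varpi^{-l}\partial^jf\|_{L^p(\varpi\,dx)},\qquad [\te]_p=\|\te\|_{L^p(\varpi\,dx)} .
\]
The measure $\varpi\,dx$ is finite, and $|\int fg|\le\|f\|_{l,p}\|g\|_{1-l,p'}$. Because $\jb\cdot^{-3/2}*\varpi\lesssim\varpi$, convolution with $\jb x^{-3/2}$ is bounded for $l=0$ and $p=1,\infty$. By interpolation and duality it is bounded for all $(l,p)$. Hence the multipliers in $\cM^j$ are bounded in these norms, with a loss of derivatives.

By \eqref{eq:env}, the quantities $\ba$, $v^\flat$ and $\ff(v)$ have $(0,p)$ norm $\lesssim_K[\te]_p$. By \eqref{eq:profile}, the fields of $u_\nu$, $\partial_xu_\nu$ and $\partial_\nu u_\nu$, and their images under $\flat$, have bounded $(1,\infty)$ norm.

\begin{lemma}\label{lem:multi}
Let $\Xi=F$ or $Z$, let $j=2$ or $3$, and let $u'=\sigma_1u_\nu+\sigma_2v$ with $\sigma_1,\sigma_2\in[0,1]$. Then $d^j\Xi(u')[f^1,\dots,f^j]=\pair Y$, where
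\[
 \|Y\|_{l,p}+\|\pair Y^\flat\|_{l,p}\lesssim\prod_i\|\ff(f^i)\|_{l_i,p_i},\qquad l=\sum l_i\le1,\qquad\frac1p=\sum\frac1{p_i}\le1 .
\]
The same holds for unweighted $L^p$ norms.
\end{lemma}

\begin{proof}
Apply \eqref{eq:shape} repeatedly. Each term of $d^j\Xi$ is obtained from the fields of $u'$ and of the $f^i$ by products, by $\partial_x$, and by $G(\eta')$, and it is linear in each $f^i$. Here $G(\eta')$ acts either on a product or on the second component of $u'$ or of some $f^i$. In the second component of $d^j\Xi$, the operators $\Lambda(\eta')$ and $H$ may be applied last, and only to products.

By Lemma~\ref{lem:DN}, $G(\eta')\varphi$ is bounded in each norm by $\bd\varphi$, and $\bd g$ is bounded by $g$. The same lemma writes $\Lambda(\eta')g$ as $Y_1+H(g+Y_2)$ with $Y$ bounded by $g$. The estimate follows from H\"older's inequality and (M1).
\end{proof}

\subsection{The corrected energy}

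The term $\jb{\chi\ba,\cU\cN}$ is cubic, but it is not localized, because $\chi$ does not decay. We remove its nonlocalized part with a weighted version of $E_3$. For a pair $f$ put $f^\chi=T_0^{-1}\cU^*(\chi f^\flat)$, so that $\jb{f^\chi,g}_E=\jb{\chi f^\flat,g^\flat}$. Define
\begin{equation}\label{eq:I3}
 I_3(v)=\int_0^1dE_3(\sigma v)[v^\chi]\,d\sigma=\int_0^1\big\langle\chi v^\flat,(Z(\sigma v)-\sigma v)^\flat\big\rangle\,d\sigma .
\end{equation}
For $\chi=1$ this is $E_3(v)$. The next lemma, proved in Appendix~\ref{A:hess}, says that the Hessian of $E_3$ almost commutes with the weight. It is the only place where the $L^2$ bound on $\psi$ in \eqref{eq:hyp} is essential.

\begin{lemma}\label{lem:hess}
For $0\le\sigma\le1$,
\[
 \big|d^2E_3(\sigma v)[F(v),v^\chi]-d^2E_3(\sigma v)[F(v)^\chi,v]\big|\lesssim_K\int\varpi\,\te^{\,21/10}\,dx .
\]
\end{lemma}

\begin{proposition}\label{prop:nl}
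Under \eqref{eq:boot},
\begin{equation}\label{eq:nl1}
 |\lambda|+|\dot\nu|\lesssim\|\ba\|_\varpi,\qquad\|\cU\cN\|_\varpi\le\gamma\|\ba\|_\varpi,\qquad|I_3(v)|\le\gamma\|\ba\|^2 .
\end{equation}
Moreover, for $\chi=\chi_R$ or $\chi=1$,
\begin{equation}\label{eq:nl2}
 \Big|\jb{\chi\ba,\cU\cN}+\frac d{dt}I_3(v)\Big|\le\gamma\|\ba\|_\varpi^2 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:N}, Taylor's formula and Lemma~\ref{lem:multi},
\[
 \|\cU\cN\|_\varpi\lesssim_K[\te]_4^2+(|\lambda|+|\dot\nu|)[\te]_2\le\gamma\big(\|\ba\|_\varpi+|\lambda|+|\dot\nu|\big).
\]
Together with \eqref{eq:beta}, this gives the first two bounds in \eqref{eq:nl1}. The unweighted form of Lemma~\ref{lem:multi} gives $|I_3|\lesssim_K\|v^\flat\|\,\|\te^{\,2}\|$. Here $\|v^\flat\|\le\gamma$ and, by interpolation, $\|v^\flat\|\lesssim_K\|\ba\|^{49/50}$. Since $\|\te^{\,2}\|\lesssim\|\ba\|^{49/25}$, the third bound follows.

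For \eqref{eq:nl2}, write $X\equiv Y$ if $|X-Y|\lesssim_K\int\varpi\te^{\,21/10}$. By \eqref{eq:gain}, it suffices to show that the left side is $\equiv0$. Note that $[\te]_3^3\equiv0$ and $|\lambda|+|\dot\nu|\lesssim_K[\te]_3$.

\emph{Step 1: removing the solitary wave from $\cN$.} We have
\[
 F(u_\nu+v)-F(u_\nu)-dF(u_\nu)v-F_2(v)=\int_0^1\!\!\int_0^1(1-\sigma_2)\,d^3F(\sigma_1u_\nu+\sigma_2v)[u_\nu,v,v]\,d\sigma_1\,d\sigma_2 .
\]
After $\flat$, this has $(1,\frac32)$ norm $\lesssim_K[\te]_3^2$, while $F_2(v)^\flat$ has $(0,\frac32)$ norm $\lesssim_K[\te]_3^2$.

The operators $T_\nu-T_0$, $\partial_xT_\nu$ and $\partial_\nu T_\nu$ multiply the first component of their argument by functions of bounded $(1,\infty)$ norm. In particular, $\|\ba-v^\flat\|_{1,3}\lesssim_K[\te]_3$. Also $T_\nu v_x=w_x-(\partial_xT_\nu)v$ and $\jb{\chi\ba,\ba_x}=-\frac12\jb{\chi'\ba,\ba}$. Hence
\begin{equation}\label{eq:step1}
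 \jb{\chi\ba,\cU\cN}\equiv\jb{\chi v^\flat,F_2(v)^\flat}.
\end{equation}

\emph{Step 2: the derivative of $I_3$.} By \eqref{eq:I3},
\begin{equation}\label{eq:dI}
 dI_3(v)[f]=\int_0^1\Big(dE_3(\sigma v)[f^\chi]+\sigma\,d^2E_3(\sigma v)[f,v^\chi]\Big)d\sigma .
\end{equation}
We insert the three terms of \eqref{eq:flatform}.

Since $F(u_\nu+v)-F(u_\nu)-F(v)=\iint d^2F(\sigma_1u_\nu+\sigma_2v)[u_\nu,v]\,d\sigma_1d\sigma_2$, both $W^\flat$ and $\ff(W)$ have $(1,3)$ norm $\lesssim_K[\te]_3$. For $f=W$, the integrand in \eqref{eq:dI} is
\[
 \big\langle\chi W^\flat,(Z(\sigma v)-\sigma v)^\flat\big\rangle+\sigma\big\langle\chi v^\flat,((dZ(\sigma v)-I)W)^\flat\big\rangle,
\]
which is $\equiv0$ by Lemma~\ref{lem:multi}.

By translation invariance, $dI_3(v)[v_x]$ is given by \eqref{eq:I3} with $-\chi'$ in place of $\chi$. Since $|\chi'|\lesssim\varpi$, it is $\equiv0$.

Finally, integrating $\frac d{d\sigma}\big(\sigma\,dE_3(\sigma v)[f^\chi]\big)$ gives
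\[
 dE_3(v)[f^\chi]=\int_0^1\Big(dE_3(\sigma v)[f^\chi]+\sigma\,d^2E_3(\sigma v)[f^\chi,v]\Big)d\sigma .
\]
Compare this with \eqref{eq:dI} for $f=F(v)$, and use Lemma~\ref{lem:hess}. We obtain
\begin{equation}\label{eq:step2}
 \frac d{dt}I_3(v)\equiv dE_3(v)[F(v)^\chi]=\big\langle\chi(Z(v)-v)^\flat,F(v)^\flat\big\rangle .
\end{equation}

\emph{Step 3: the cancellation.} Write $Z=Z(v)$. By \eqref{eq:ham}, the sum of the right sides of \eqref{eq:step1} and \eqref{eq:step2} is
\[
 \jb{\chi Z^\flat,(F_1Z)^\flat}-\jb{\chi v^\flat,(F_1v)^\flat}=\tfrac12\big\langle i[h(D)-cD,\chi](Z-v)^\flat,(Z+v)^\flat\big\rangle,
\]
because $(F_1f)^\flat=-i(h(D)-cD)f^\flat$. The entries of the commutator are $\pm i[m(D),\chi]$.

The symbol $m$ is $C^1$ and smooth up to $k=0$ from each side. Hence $m(D)=\kappa_m*(1-\partial_x^2)^2$ with $|\kappa_m|\lesssim\jb x^{-3}$. Considering $|x-y|\le\jb x/2$ and its complement separately, we find
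\begin{equation}\label{eq:chi}
 |\chi(x)-\chi(y)|\lesssim\varpi(x)\jb{x-y}^{11/10}.
\end{equation}
The commutator is therefore bounded from the $(0,p)$ norm to the $(1,p)$ norm, with a loss of derivatives. The last expression is at most $C\|(Z-v)^\flat\|_{0,3/2}\|(Z+v)^\flat\|_{0,3}\lesssim_K[\te]_3^3$.
\end{proof}

\subsection{Orbital and asymptotic stability}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Insert Proposition~\ref{prop:nl} into Proposition~\ref{prop:decay}. For $\gamma$ small,
\begin{equation}\label{eq:final}
 \|\ba(t)\|^2+\int_0^t\|\ba\|_\varpi^2\,dt'\lesssim\|\ba(0)\|^2\lesssim\delta^2,
\end{equation}
with a constant independent of $K$ and $t$.

By Lemma~\ref{lem:multi}, $Z(u_\nu+\sigma v)^\flat$ is bounded in $H^1$, independently of $K$. Since $v_2=\varphi+Bv_1$, it follows that $|E(u_\nu+v)-E(u_\nu)|\lesssim\|\ba\|$. Conservation of energy and $\frac d{d\nu}E(u_\nu)>0$ now give $|\nu(t)-1|\lesssim\delta$.

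For small $\delta_0$ these bounds improve \eqref{eq:boot} by a factor of two. By continuity they hold on $[0,T)$. Put $c(t)=c_{\nu(t)}$. Then $|\dot\xi-c_*|\lesssim\delta$ by \eqref{eq:nl1}. As at $t=0$, the bound $\|v_1\|_{H^1}\lesssim1$ gives $\|u_\nu+v-u_*\|_*\lesssim\|\ba\|+|\nu-1|$. Finally, $\|v_1\|_\varpi\lesssim\|\ba\|_\varpi$ by (M1). This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
The function $\|\ba(t)\|_\varpi^2$ is integrable by \eqref{eq:final}. It is Lipschitz because $\|\ba_t\|\lesssim_K1$. Hence it tends to zero. So do $\lambda$ and $[\te]_2$, and $e\to0$ uniformly on compact sets. By \eqref{eq:env}, $\ff(v)\to0$ uniformly on compact sets. It remains to show that $\nu(t)$ converges.

Take $\chi=1$. By \eqref{eq:pot1}, \eqref{eq:nl1} and \eqref{eq:nl2},
\[
 \Big|\frac d{dt}\Big(\tfrac12\|\ba\|^2+E_3(v)\Big)\Big|\lesssim\|\ba\|_\varpi^2 ,
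\]
so the quantity in parentheses converges. It differs from $E(v)$ by $\frac12\jb{\ba-v^\flat,\ba+v^\flat}$, which is $\lesssim_K[\te]_2^2$. Thus $E(v)$ converges. Moreover,
\[
 E(u)-E(u_\nu)-E(v)=\int_0^1\!\!\int_0^1\big\langle(dZ(\sigma_1u_\nu+\sigma_2v)u_\nu)^\flat,v^\flat\big\rangle\,d\sigma_1\,d\sigma_2 .
\]
By Lemma~\ref{lem:multi}, the first factor has bounded $(1,2)$ norm. The right side is therefore $\lesssim_K[\te]_2$, and it tends to zero. Since $E(u)$ is constant, $E(u_{\nu(t)})$ converges, and so does $\nu(t)$.
\end{proof}

\appendix
\section{Details of the estimates}

\subsection{Proof of Lemma~\ref{lem:DN}}\label{A:DN}

By density, take $\varphi\in H^2$. Let $z(x)=x+i\eta(x)$. The function $f=\varphi_x-iG\varphi$ is the $x$-derivative of the trace of the holomorphic function $\Phi+i\Psi$. The Plemelj formula gives
\[
 f(x)=-\frac i\pi\,\mathrm{p.v.}\!\int\frac{z'(x)f(y)}{z(x)-z(y)}\,dy=-iHf-\frac i\pi\,\partial_x\!\int\log(1+i\Delta)f(y)\,dy,\qquad\Delta=\frac{\eta(x)-\eta(y)}{x-y}.
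\]
Take imaginary parts and integrate in $x$:
\[
 \Lambda\varphi-H\varphi=\frac1\pi\int\Big(\tfrac12\log(1+\Delta^2)\,\varphi_x(y)+(\arctan\Delta-\Delta)\,G\varphi(y)\Big)dy+[\eta,H]G\varphi .
\]

Call an operator \emph{admissible} if its kernel satisfies \eqref{eq:kernel}. The function $\Delta$ and its derivatives are $O\big(\jb{x-y}^{-1}(\eta^*(x)+\eta^*(y))\big)$. Hence the two kernels under the integral are admissible.

Let $\vartheta_0\in C_c^\infty$ equal one near zero, and let $P=\vartheta_0(D)$. The kernel of $[\eta,H(I-P)]$ is $\Delta$ times a Schwartz function of $x-y$, so it is admissible. The operators $\eta P$ and $P\eta$ are admissible as well, and
\[
 [\eta,HP]G\varphi=\eta P(HG\varphi)-HP(\eta G\varphi).
\]
Thus $\Lambda\varphi-H\varphi=Y_1+HY_2$, where $Y\in L^2$ is obtained from $(\varphi_x,G\varphi,HG\varphi)$ by admissible operators.

Differentiating this identity gives
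\[
 G\varphi=|D|\varphi+\partial_xY_1+|D|Y_2,\qquad HG\varphi=-\varphi_x+|D|Y_1-\partial_xY_2 .
\]
Therefore $Y=\cK_0\bd\varphi+\cK_1Y$. Both $\cK_0$ and $\cK_1$ are admissible, after increasing $n'$. Indeed, $\partial_x$ and $|D|$ are differential operators composed with kernels of size $\jb x^{-2}$, and
\begin{equation}\label{eq:tree}
 \int\jb{x-z}^{-2}\jb{z-y}^{-2}\eta^*(z)\,dz\lesssim\jb{x-y}^{-2}\big(\eta^*(x)+\eta^*(y)\big).
\end{equation}
This inequality follows from $\jb\cdot^{-2}*\eta^*\lesssim\eta^*$, since one of $|x-z|$ and $|z-y|$ is at least $|x-y|/2$.

It also shows that $\cK_1^j\cK_0$ satisfies \eqref{eq:kernel} with the additional factor $(C\sup\eta^*)^j$. Here the $x$-derivatives fall on the first factor and the $y$-derivatives on the last. For small $\eta$ the series $\cK=\sum_j\cK_1^j\cK_0$ converges. \qed

\subsection{Proof of Lemma~\ref{lem:flat}}\label{A:flat}

The terms $ck$ and $\pm1$ in $h$ give no error. Let $\kappa$ be the kernel of $m'(D)$. The measure $m'''$ has total variation $O(\e^2)$, so $|\kappa(x)|\lesssim\e^2x^{-2}$. The kernel of $i[m(D),\chi]+\rho\,m'(D)\rho$ is $\kappa(x-y)J(x,y)$, where
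\[
 J(x,y)=\rho(x)\rho(y)+\frac{\chi(x)-\chi(y)}{x-y}.
\]
The function $J$ is symmetric and vanishes on the diagonal. Hence $|J|\lesssim|x-y|^2\jb x^{-29/10}$ for $|x-y|\le\jb x/2$. Elsewhere, $|x-y|\gtrsim\jb x+\jb y$ and $|J|\lesssim\jb x^{-9/20}\jb y^{-9/20}$. In both cases
\[
 |\kappa(x-y)J(x,y)|\lesssim\e^2\jb x^{-29/20}\jb y^{-29/20}.
\]
The lemma follows from $\int\jb x^{-29/20}|\ba|\,dx\lesssim\|\ba\|_\loc$. \qed

\subsection{Proof of Lemma~\ref{lem:pot}}\label{A:pot}

Put $V_0=V-c$, $A_0=\sqrt A-\sqrt\e$ and $A_1=VA_x/(2A)$. By \eqref{eq:coef}, these functions and their derivatives are $O(\e^2\jb x^{-7/5})$. For $A_0$ and $A_1$ the factor $\e^2$ improves to $\e^{7/2}$. With $Y=\cK\bd\varphi$ and $w'=(r',\varphi')$,
\begin{align*}
 \jb{\cP w,w'}_\cX={}&\int\big(-(V_0r)_x+A_1r+A_0|D|\varphi\big)r'-\int(V_0\varphi_x+A_0r)|D|\varphi'\\
 &+\int\sqrt A\,\big(\partial_xY_1+|D|Y_2\big)r'+\int\big(Y_1|D|\varphi'+Y_2\varphi'_x\big).
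\end{align*}
Since $\eta_\nu^*\lesssim\e^2\jb x^{-7/5}$, the bound \eqref{eq:kernel} and (M1) give
\begin{equation}\label{eq:Y}
 \|Y\|_{H^{2,7/10}}\lesssim\e^2\|\bd\varphi\|_{H^{-1,-7/10}}\lesssim\e^2\|\ba\|_\loc .
\end{equation}

For \eqref{eq:pot1}, take $w'=\cU^*(\chi\ba)$. By (M1), the fields of $w$ and $w'$ are bounded in $H^{-1/2,-7/10}$ by $C\|\ba\|_\loc$. Thus \eqref{eq:Y} controls the second line.

In the first line, split both $w$ and $w'$ by $P$ and $I-P$. The fields of $Pw$ and $Pw'$ are bounded in $H^{2,-7/10}$. Hence every term with a factor $P$ is $O(\e^2\|\ba\|_\loc^2)$. The remaining term is $\jb{\chi\ba,\mathcal W\ba}$, where $\mathcal W=\cU_1\mathcal W_0\cU_1^*$. Here $\cU_1=\cU(I-P)$, written in the variables $(r,|D|^{1/2}\varphi)$, is a classical multiplier of order zero, uniformly in $\e$, and
\[
 \mathcal W_0=\begin{pmatrix}-\partial_xV_0+A_1&A_0|D|^{1/2}\\-|D|^{1/2}A_0&-|D|^{1/2}V_0\partial_x|D|^{-1/2}\end{pmatrix}.
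\]
Because of the factors $I-P$, the powers of $|D|$ may be replaced by classical symbols. The diagonal entries are $-V_0\partial_x$ up to order zero, and the off-diagonal part is skew-symmetric. By the standard symbol calculus, $\mathcal W+\mathcal W^*$ has order zero. The operator
\[
 \chi\mathcal W+\mathcal W^*\chi=\chi(\mathcal W+\mathcal W^*)+[\mathcal W^*,\chi]
\]
therefore has order zero, with symbol of size $\e^2\jb x^{1/10-7/5}\le\e^2\jb x^{-6/5}$. This proves \eqref{eq:pot1}.

For \eqref{eq:pot2}, we may assume that $\zeta$ is real with norm one. By (M3), the operator $\cL^0$ contributes
\[
 \e^2\int a_0(|D|+1)\zeta_x\,dx+O(\e^{5/2}\|\ba\|_\loc).
\]
For $\cP$, take $w'=\cU^*(\zeta,0,0)$. By (M2), $r'-\zeta$ and $\bd\varphi'$ are $O(\e^{1/2})$ in $H^{3,7/10}$, and $r-a_0=O(\e^{1/2}\|\ba\|_\loc)$ in $H^{-1,-3/5}$. Also $\sqrt A=O(\e^{1/2})$. Up to $O(\e^{5/2}\|\ba\|_\loc)$, the only remaining term is $\int V_0a_0\zeta_x$. By \eqref{eq:coef} it equals $-2\e^2\int Qa_0\zeta_x$, up to an error of the same size. \qed

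\subsection{Proof of Lemma~\ref{lem:hess}}\label{A:hess}

There is nothing to prove if $\chi=1$ or $\ba=0$. Let $f$ denote either $v$ or $F(v)$. Then $\|f\|_{H^n\times H^n}\lesssim_K1$. Moreover,
\begin{equation}\label{eq:fenv}
 |\partial^jf^\flat|+|\partial^j\ff(f)|\lesssim_K\te .
\end{equation}
For $v$ this is \eqref{eq:env}. For $F(v)$, note that $(F_1v)^\flat=-i(h(D)-cD)v^\flat$. By \eqref{eq:ww} and Lemma~\ref{lem:DN}, $F_2(v)=\pair Y$ with $|\partial^jY|\lesssim_K\te$. Now use (M1) and \eqref{eq:conv}.

Throughout the proof, $\Gamma=\te(x)^{-4/5}\ge1$.

\emph{Step 1: the fields of $f^\chi$.} We claim that
\begin{equation}\label{eq:rem}
 \partial^j\ff(f^\chi)=\chi\,\partial^j\ff(f)+\mathcal R,\qquad\|\varpi^{-1}\mathcal R\|_{L^{21}(\varpi\,dx)}\lesssim_K\Big(\int\varpi\,\te^{\,21/10}\Big)^{1/21}.
\end{equation}
By (M1), $\partial^j\ff(f)=q(D)f^\flat$ and $\partial^j\ff(f^\chi)=q(D)(\chi f^\flat)$, where $q$ has the form \eqref{eq:conv}. The terms in which a derivative falls on $\chi$ are convolutions of $\kappa_q$ with functions of size $\lesssim_K\varpi\te$. They satisfy \eqref{eq:rem}. With $\bb=(1-\partial_x^2)^Jf^\flat$, the remaining term is
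\[
 \int k_x(y)\,\bb(y)\,dy,\qquad k_x(y)=\kappa_q(x-y)\big(\chi(y)-\chi(x)\big).
\]
Split the integral smoothly at $|x-y|\sim\Gamma$. By \eqref{eq:chi} and \eqref{eq:fenv}, the inner part is $\lesssim_K\varpi(x)\Gamma^{11/10}\te(x)$.

For the component $b_0$ we have $|\kappa_q|\lesssim\jb x^{-2}$. By \eqref{eq:chi} and the Cauchy--Schwarz inequality, the outer part is $\lesssim_K\varpi(x)\Gamma^{-2/5}$.

For the components $b_\pm$, the definition of $\cU$ gives $b_\pm=|D|^{1/2}g_\pm$ with $\|g_\pm\|\lesssim_K1$. Decompose the outer part of $k_x$ into smooth pieces $k_{x,i}$ supported in $|x-y|\sim2^i\gtrsim\Gamma$. On such a set, the $L^2$ norm of $\chi'$ is $O(\varpi(x)2^{11i/10})$. Together with \eqref{eq:conv} and \eqref{eq:chi}, this gives
\[
 \|k_{x,i}\|\lesssim\varpi(x)2^{i/10},\qquad\|\partial_yk_{x,i}\|\lesssim\varpi(x)2^{-2i/5},\qquad\big\||D|^{1/2}k_{x,i}\big\|\lesssim\varpi(x)2^{-3i/20}.
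\]
The outer part is therefore $\lesssim_K\varpi(x)\Gamma^{-3/20}$. By the choice of $\Gamma$, the sum of all parts is $\lesssim_K\varpi\,\te^{\,3/25}\le\varpi\,\te^{\,1/10}$. This proves \eqref{eq:rem}.

\emph{Step 2: the Hessian.} Let $\eta,\psi,U,B$ now refer to the state $\sigma v$. By \eqref{eq:shape},
\begin{align*}
 d^2E(\sigma v)[f,g]={}&\big\langle G(\eta)(f_2-Bf_1),\,g_2-Bg_1\big\rangle+\int(U-\eta)(f_1g_{2,x}+g_1f_{2,x})\\
 &+\int(\e+\eta-\psi_x+BU_x)f_1g_1 .
\end{align*}
By \eqref{eq:env} and Lemma~\ref{lem:DN}, the functions $\eta^*$, $\eta$, $\psi_x$, $U$, $B$ and their derivatives are $\lesssim_K\te$.

Subtract $\jb{f,g}_E$ and insert Lemma~\ref{lem:DN} for $G(\eta)$. Write $|D|$, $\partial_x$ and the identity as differential operators composed with kernels of size $\jb x^{-2}$, and use \eqref{eq:tree} with $\te$ in place of $\eta^*$. This expresses $d^2E_3(\sigma v)[f,g]$ as a finite sum of terms
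\[
 \iint\mathcal H(x,y)\,\partial^i\ff(f)(x)\,\partial^j\ff(g)(y)\,dx\,dy,\qquad|\mathcal H(x,y)|\lesssim_K\jb{x-y}^{-2}\big(\te(x)+\te(y)\big).
\]

\emph{Step 3: the difference.} Insert \eqref{eq:rem} into this representation. By \eqref{eq:fenv}, the terms containing $\mathcal R$ are
\[
 \lesssim_K\int|\mathcal R|\,\big(\te^{\,2}+\jb\cdot^{-2}*\te^{\,2}\big)\,dx\lesssim_K\int\varpi\,\te^{\,21/10}\,dx,
\]
by H\"older's inequality for $\varpi\,dx$ with exponents $21$ and $21/20$.

The other terms contain the factor $\chi(x)-\chi(y)$. By symmetry in $(x,y)$ and \eqref{eq:chi}, they are
\[
 \lesssim_K\int\varpi\,\te^{\,2}\,\big(\jb\cdot^{-9/10}*\te\big)\,dx .
\]
Split the convolution at $|x-y|=\Gamma$. The inner part is $\lesssim\Gamma^{3/5}\te(x)$. Since $\te$ is bounded in $L^{100/49}$, the outer part is $\lesssim\Gamma^{-39/100}$. Both are $\lesssim\te(x)^{1/10}$, and the lemma follows. \qed

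\end{document}
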